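\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On Vortex Stretching in Three Dimensions:\\ Tied vortex lines and generic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a condition on the vortex lines of a 3D Euler flow which forces the maximum of the vorticity to blow up or to grow like a power of time. The condition involves no symmetry, and it is dense among compactly supported vorticities in $C^\alpha$ for every $\alpha<1$. It follows that unbounded growth of $\|\omega(t)\|_{L^\infty}$ is generic in the corresponding little H\"older spaces, in $\R^3$, in star-shaped domains, and in periodic pipes and channels. This proves Yudovich's three-dimensional conjecture in these spaces. For small $\alpha$ we also obtain generic growth on the torus and in any smooth bounded domain, among data whose vorticity has a zero.
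\end{abstract}

\tableofcontents

\section{Introduction}

The velocity $u$ and the vorticity $\omega=\curl u$ of an ideal fluid in three dimensions satisfy
\[
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,
\]
\[
\partial_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u .
\]
Vortex lines move with the fluid, and the vorticity increases when they are stretched. It has been believed since Taylor \cite{Tay} that such stretching is the rule. Yudovich \cite{Yud1,Yud2} conjectured that almost every flow which does not break down in finite time deteriorates in infinite time. In two dimensions this means unbounded growth of $\nabla\omega$, and in three dimensions it means unbounded growth of $\omega$ itself. After work of Nadirashvili \cite{Nad}, Koch \cite{Koch} and Drivas--Elgindi--Jeong \cite{DEJ}, among others, the two-dimensional conjecture was proved on the torus and the plane, in the sense of Baire category, by Alazard and Said \cite{AS}.

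In three dimensions, many particular solutions with unbounded vorticity are now known. Finite-time blow-up has been obtained from $C^{1,\alpha}$ velocities (\cite{E,CMZ}, and \cite{Shk,Chen,SWZZ} for all $\alpha<\frac13$), from smooth data in the presence of a boundary \cite{CH}, and very recently from smooth data without a boundary \cite{OAI,Zheng,ABC}. Infinite-time growth is known for axisymmetric flows with a further odd symmetry \cite{CJ,EY,Rings}. All of these works start from a specially designed configuration. Near an arbitrary datum one has the ill-posedness theorem of Bourgain and Li \cite{BL}, but it concerns spaces such as $C^1$ in which the equation is not well-posed. In a well-posedness class, the method of \cite{Koch,AS} adds a perturbation at a very small scale. The amplitude of that perturbation is very small too, so the method detects growth of derivatives of $\omega$ and not growth of $\omega$.

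The aim of this paper is to show that growth of the vorticity maximum is typical. The idea comes from the construction of spiraling vortex patches by Elgindi and Jeong \cite{EJ}. In that work the rotation rate at a corner is fixed by an exact local law, the rotation rate of the bulk is fixed by conserved quantities, and the two rates differ. A material curve from the corner to the bulk must then wind linearly in time. In three dimensions there is no winding number, and we use instead the \emph{action} $\int(\frac12|u|^2-p)\,dt$ of a particle. In the irrotational fluid at the wall, or at infinity, the action obeys Bernoulli's law. In the bulk it grows faster on average, by an amount fixed by the energy. Hence the circulation along a material curve from one region to the other grows linearly in time. If the curve is made of vortex lines, the vorticity has to grow.

Our first result (Theorem \ref{thm:tied}) makes this precise. A H\"older continuous field may have many integral curves through a point. Roughly speaking, we call a vorticity \emph{tied} if one can travel between any two points of its support in bounded time, moving forwards and backwards along vortex lines. We prove that a tied vorticity satisfies
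\[
\|\omega(t)\|_{L^\infty}\ge ct^\gamma-C
\]
at \emph{every} time of its existence. Here $\gamma$ is any number below $\frac5{23}$ in $\R^3$, and any number below $\frac58$ in a star-shaped domain, pipe or channel. The condition is invariant under volume-preserving diffeomorphisms, so it forces growth on a whole isovortical class.

Our second result (Theorems \ref{thm:dense} and \ref{thm:generic}) is that every smooth vorticity with a compactly supported potential can be tied by a perturbation which is small in $C^\alpha$, for any $\alpha<1$. Consequently, for a dense $G_\delta$ set of data, the solution either blows up or satisfies $\limsup t^{-\gamma}\|\omega(t)\|_{L^\infty}=\infty$. In $\R^3$ all the data are supported in one fixed ball, so the growth cannot be produced by placing a weak copy of a known example far away.

Our third result (Theorem \ref{thm:local}) localizes the mechanism near a zero of the vorticity, where the rest of the fluid acts almost as a linear flow. This removes all assumptions on the shape of the domain and covers $\T^3$, at the price of assuming $\alpha<\frac1{30}$.

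We stress that our perturbations are not Lipschitz, and the conjecture in smoother topologies is not settled here. Nor do we decide whether the growth takes place in finite or in infinite time.

Several tools are borrowed. The transported potential $m$ is the impulse density of Kuz'min and Oseledets \cite{Kuz,Ose}. Our virial identities are variants of the conservation law of Shankar \cite{Sha}, which was used in \cite{AS} to show that planar flow maps have unbounded gradient. Mirror-symmetric plugs and the choice of disjoint sections come from Wilson \cite{Wil}, and the use of ever finer flows on successive time intervals goes back to Aizenman \cite{Aiz}. The Baire argument follows \cite{Hani,AS}.

\subsection*{Outline of the paper}

Section \ref{sec:prelim} contains the notation and the classical facts that we need. In Section \ref{sec:growth} we show that tied vorticities grow, and in Section \ref{sec:dense} that they are dense. Section \ref{sec:local} treats general domains.

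\section{Preliminaries}\label{sec:prelim}

\subsection*{Notations and definitions}

\begin{itemize}
\item We write $\T=\R/\Z$, $\|\cdot\|_q$ for the $L^q$ norm, $B_x(r)$ for the open ball, and $\osc_Af=\sup_Af-\inf_Af$. In the plane, $\nabla^\perp=(-\partial_2,\partial_1)$.

\item In Sections \ref{sec:growth} and \ref{sec:dense} the fluid domain is one of the following.
\begin{itemize}
\item[(W)] $\Omega=\R^3$.
\item[(S)] $\Omega=\Omega'\times\T^{3-d}$, where $d\in\{1,2,3\}$ and $\Omega'\subset\R^d$ is smooth, bounded and star-shaped about $0$.
\end{itemize}
The cases $d=1,2$ are the periodic channel and pipe. In case (S), $x'$ is the component of $x$ in $\R^d$, so that $x'\cdot n\ge0$ on $\partial\Omega$ for the outer normal $n$. In Section \ref{sec:local}, $\Omega$ is $\T^3$ or any smooth bounded domain. Velocities are always tangent to $\partial\Omega$.

\item $\mathbb P$ is the Leray projection, and $\mathcal B$ is the Biot--Savart operator of $\R^3$. A compactly supported divergence-free field $\omega$ has mean zero. Hence $u=\mathcal B\omega$ satisfies $|u|+|x||\nabla u|=O(|x|^{-3})$ at infinity.

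\item A \emph{chain} of a continuous vector field $b$ is a finite concatenation of integral curves of $b$ and of $-b$. Its \emph{duration} is the total length of their time intervals.
\end{itemize}

\subsection*{Classical well-posedness results}

For the following statement see \cite[Chapter 4]{MB}, \cite{BKM,Fer,Koch} and \cite[Section 2]{DE}.

\begin{theoremA}
Let $0<\alpha<1$ and let $u_0\in C^{1,\alpha}(\overline\Omega)$ be divergence-free and tangent to $\partial\Omega$. If $\Omega=\R^3$, assume that $u_0=\mathcal B\omega_0$ with $\omega_0$ compactly supported. Then there is a unique classical solution on a maximal interval $[0,T^*)$, bounded in $C^{1,\alpha}$ on compact subintervals. Its energy $E=\frac12\|u\|_2^2$ is constant. Its flow $\Phi_t$ is a volume-preserving $C^{1,\alpha}$ diffeomorphism, and
\begin{equation}\label{eq:cauchy}
\omega(t)\circ\Phi_t=D\Phi_t\,\omega_0 .
\end{equation}
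If $T^*<\infty$, then $\int_0^{T^*}\|\omega(t)\|_\infty\,dt=\infty$.
\end{theoremA}

\begin{remark}\label{rem:basic}
We shall use two standard facts.
\begin{itemize}
\item For every $\theta>\frac35$,
\begin{equation}\label{eq:vel}
\|u\|_\infty\le C(1+\|\omega\|_\infty)^\theta,
\end{equation}
where $C$ depends on $\Omega$, $\theta$ and an upper bound for $E$. In $\R^3$ this follows by optimizing $\|u\|_\infty\le C(r\|\omega\|_\infty+r^{-3/2}\|u\|_2)$ in $r$. In the other domains it follows from $\|u\|_{W^{1,q}}\le C_q(\|\omega\|_q+\|u\|_2)$ and the Gagliardo--Nirenberg inequality, whose exponent $3q/(5q-6)$ tends to $\frac35$.

\item Let $N(t)$ be continuous. Among the data of Theorem A, the condition
\begin{equation}\label{eq:closed}
T^*=\infty\quad\text{and}\quad\|\omega(t)\|_\infty\le N(t)\ \text{ for all }t\ge0
\end{equation}
is closed under $L^2$ convergence. Indeed, suppose that the $u_0^k$ satisfy it and $u_0^k\to u_0$. For $t<T^*(u_0)$ the energy inequality gives $\|u^k(t)-u(t)\|_2\le\|u^k_0-u_0\|_2\exp\int_0^t\|\nabla u\|_\infty$. So $\omega^k(t)\to\omega(t)$ as distributions, and $\|\omega(t)\|_\infty\le N(t)$. Theorem A then gives $T^*(u_0)=\infty$.
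\end{itemize}
\end{remark}

\section{Growth of tied vorticities}\label{sec:growth}

\begin{definition}
Let $0<\beta<1$ and let $K\subset\Omega$ be compact with non-empty interior. A field $\omega_0$ is \emph{tied} on $K$ if $\omega_0=\curl m_0$ for some $m_0\in C^{1,\beta}$ supported in $K$, and there is a constant $L$ such that
\begin{equation}\label{eq:tied}
\osc_Kf\le L\sup_K|\omega_0\cdot\nabla f|\qquad\text{for every $f$ which is $C^1$ near $K$.}
\end{equation}
\end{definition}

Inequality \eqref{eq:tied} holds if any two points of a dense subset of $K$ are joined in $K$ by a chain of $\omega_0$ of duration at most $L$. It implies $\omega_0\not\equiv0$.

We take $u_0=\mathbb Pm_0$ as the initial velocity, so that $E>0$. In case (W) this equals $\mathcal B\omega_0$. In case (S) any other velocity with the same curl differs from it by a constant vector in the periodic directions. By Galilean invariance this does not affect $T^*$ or $\|\omega(t)\|_\infty$. Set
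\[
\gamma_*=\tfrac5{23}\ \text{ in case (W)},\qquad\gamma_*=\tfrac58\ \text{ in case (S)}.
\]

\begin{theorem}\label{thm:tied}
Let $\omega_0$ be tied and let $0<\gamma<\gamma_*$. Then
\begin{equation}\label{eq:main}
(Et)^\gamma\le C\big(1+\|\omega_0\|_\infty+\|\omega(t)\|_\infty\big)\qquad\text{for all }0\le t<T^*.
\end{equation}
The constant depends only on $\Omega$, $\gamma$, and upper bounds for $L$, $E$ and $\|m_0\cdot\omega_0\|_\infty$. In particular $\sup_{t<T^*}\|\omega(t)\|_\infty=\infty$.
\end{theorem}

We first describe how the potential is transported. Let $\Phi$ be a volume- and orientation-preserving $C^{1,\beta}$ embedding of a neighborhood of $K$ into $\Omega$. Define $m$ and $\omega$ by
\begin{equation}\label{eq:push}
m\circ\Phi=(D\Phi)^{-T}m_0,\qquad\omega\circ\Phi=D\Phi\,\omega_0,
\end{equation}
and by zero outside $\Phi(K)$. Pull-back commutes with the exterior derivative, so $\curl m=\omega$ as distributions. Moreover,
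\begin{equation}\label{eq:inv}
(m\cdot\omega)\circ\Phi=m_0\cdot\omega_0,\qquad(\omega\cdot\nabla f)\circ\Phi=\omega_0\cdot\nabla(f\circ\Phi).
\end{equation}

\begin{remark}
By \eqref{eq:inv}, the image of a tied field under a smooth volume-preserving deformation is tied, with the same $L$ and the same $\|m_0\cdot\omega_0\|_\infty$. So the isovortical class of a tied field contains no steady state, no traveling wave, and no other solution with bounded vorticity.
\end{remark}

The next two lemmas hold for any $\Phi$ as above and do not use the Euler equation.

\begin{lemma}\label{lem:osc}
Let $\omega_0$ be tied. Let $u=m+\nabla\sigma$ be divergence-free and tangent to $\partial\Omega$, with $\sigma\in C^1(\overline\Omega)$. In case (W) assume that $u=\mathcal B\omega$. Then
\[
\osc_\Omega\sigma\le L\big(\|u\|_\infty\|\omega\|_\infty+\|m_0\cdot\omega_0\|_\infty\big).
\]
\end{lemma}

\begin{proof}
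By \eqref{eq:inv}, $\omega_0\cdot\nabla(\sigma\circ\Phi)=(u\cdot\omega)\circ\Phi-m_0\cdot\omega_0$. Hence \eqref{eq:tied} gives the stated bound for the oscillation over $\Phi(K)$.

It remains to apply the maximum principle. Let $g=(\sigma-\max_{\Phi(K)}\sigma)_+$. Since $m=0$ where $g>0$,
\[
\int_\Omega|\nabla g|^2=\int_\Omega u\cdot\nabla g=0 .
\]
In case (W) the integration by parts is allowed because $\nabla\sigma=u=O(|x|^{-3})$ at infinity, which also makes $g$ bounded. Thus $g$ is constant, and it vanishes on $\Phi(K)$. The minimum is treated in the same way.
\end{proof}

\begin{lemma}\label{lem:moment}
Let $\Omega=\R^3$, let $\omega_0$ be tied, let $u=\mathcal B\omega$, and let $X$ be an affine vector field. Then
\begin{equation}\label{eq:self}
\int m\cdot(u\cdot\nabla X-X\cdot\nabla u)=\int u\cdot(u\cdot\nabla X)+\frac{\dv X}2\int|u|^2 .
\end{equation}
Moreover $\diam\Phi(K)\le R:=L\|\omega\|_\infty$, and for $x_0\in\Phi(K)$,
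\begin{equation}\label{eq:moment}
\Big|\int m\cdot X\Big|\le C\Big(R^{3/2}\|u\|_2+R^2L\big(\|u\|_\infty\|\omega\|_\infty+\|m_0\cdot\omega_0\|_\infty\big)\Big)\sup_{B_{x_0}(2R)}|X| .
\end{equation}
\end{lemma}

\begin{proof}
The field $u-m$ is continuous and curl-free, so it equals $\nabla\sigma$ with $\sigma\in C^1$. The field $Z=u\cdot\nabla X-X\cdot\nabla u$ is continuous and $O(|x|^{-3})$. It is divergence-free because $\dv X$ is constant. Since $\sigma$ is bounded, $\int m\cdot Z=\int u\cdot Z$, and \eqref{eq:self} follows.

The bound on the diameter is \eqref{eq:tied} for $f=e\cdot\Phi$ with $|e|=1$. Finally, take a cutoff $\chi$ equal to $1$ on $B_{x_0}(R)$ and supported in $B_{x_0}(2R)$, with $|\nabla\chi|\le C/R$. Then
\[
\int m\cdot X=\int\chi\,u\cdot X+\int(\sigma-\sigma(x_0))\dv(\chi X),
\]
and \eqref{eq:moment} follows from Lemma \ref{lem:osc}.
\end{proof}

Now let $\Phi=\Phi_t$ be the flow of a solution $u$. Then \eqref{eq:push} gives $\frac d{dt}(m\circ\Phi_t)=-((Du)^Tm)\circ\Phi_t$. Changing variables, we find for any $C^1$ field $X(t,x)$ that
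\begin{equation}\label{eq:transport}
\frac d{dt}\int m\cdot X=\int m\cdot(\partial_tX+u\cdot\nabla X-X\cdot\nabla u).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:tied}]
By \eqref{eq:cauchy}, the field $\omega$ in \eqref{eq:push} is the vorticity at time $t$. Put $M(t)=1+\|\omega(t)\|_\infty$, and let $\theta>\frac35$.

\medskip\noindent\emph{Case (S).} Write $u_0=m_0+\nabla\sigma_0$ and define the action $\sigma$ by
\[
\sigma(t,\Phi_t(a))=\sigma_0(a)+\int_0^t\big(\tfrac12|u|^2-p\big)(s,\Phi_s(a))\,ds .
\]
The Euler equation gives $\frac d{dt}\big(D\Phi_t^T\,u\circ\Phi_t\big)=\nabla\big((\frac12|u|^2-p)\circ\Phi_t\big)$. Integrating in time yields Weber's formula $u=m+\nabla\sigma$. We compare the mean action of the bulk with a mean action of the wall:
\[
G(t)=d\int_\Omega\sigma-\int_{\partial\Omega}\sigma\,x'\cdot n .
\]
Since $x'\cdot n\ge0$ and $\int_{\partial\Omega}x'\cdot n=d|\Omega|$, we have $|G|\le d|\Omega|\osc_\Omega\sigma$. By Lemma \ref{lem:osc} and \eqref{eq:vel}, $|G(t)|\le CM(t)^{1+\theta}$.

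In the bulk, $\frac d{dt}\int_\Omega\sigma=E-\int_\Omega p$. On the wall $m=0$, so $u=\nabla\sigma$ there and $\partial_t\sigma=-\frac12|u|^2-p$. The field $x'$ is a gradient, so $\int_\Omega u\cdot x'=0$ at all times. Testing the Euler equation with $x'$ therefore gives
\[
0=\int_\Omega|u'|^2+d\int_\Omega p-\int_{\partial\Omega}p\,x'\cdot n,
\]
where $u'$ is the component of $u$ in $\R^d$. Combining these three relations eliminates the pressure:
\[
\frac{dG}{dt}=d\,E+\int_\Omega|u'|^2+\frac12\int_{\partial\Omega}|u|^2\,x'\cdot n\ \ge E .
\]
Hence $Et\le C(M(0)+M(t))^{1+\theta}$. This is \eqref{eq:main} with $\gamma=1/(1+\theta)$.

\medskip\noindent\emph{Case (W).} Taking $X$ constant in \eqref{eq:transport} and \eqref{eq:self} shows that the impulse $\int m$ is conserved. Choose a unit vector $e$ orthogonal to it, and set
\[
G(t)=\int(m\cdot e)\,\big((x-x_0)\cdot e\big)\,dx .
\]
By the choice of $e$, this does not depend on $x_0$. With $x_0$ fixed, \eqref{eq:transport} and \eqref{eq:self} give
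\[
\frac{dG}{dt}=\int(u\cdot e)^2+E\ge E .
\]
With $x_0\in\Phi_t(K)$, \eqref{eq:moment} and \eqref{eq:vel} give $|G(t)|\le CM(t)^{4+\theta}$. This is \eqref{eq:main} with $\gamma=1/(4+\theta)$.

\medskip
The last assertion follows from \eqref{eq:main} if $T^*=\infty$, and from Theorem A otherwise.
\end{proof}

\section{Generic growth of the vorticity}\label{sec:dense}

Let $D$ be a fixed open ball in case (W), and let $D=\Omega$ in case (S).

\begin{theorem}\label{thm:dense}
Let $0<\beta<1$ and $\bar m\in C_c^\infty(D;\R^3)$. There are fields $m_0\in C_c^{1,\beta}(D)$, arbitrarily close to $\bar m$ in $C^{1,\beta}$, such that $\curl m_0$ is tied, with potential $m_0$, on a smooth compact domain $K\subset D$.
\end{theorem}

We first draw the main consequence. Let $\mathcal X^\alpha$ be the closure of $\{\curl\bar m:\bar m\in C^\infty_c(D)\}$ in $C^\alpha$. When $D$ is a ball, it consists of all divergence-free fields in the little H\"older space on $\overline D$ which vanish on $\partial D$. In the pipe and the channel we give the velocity zero mean in the periodic directions.

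\begin{theorem}\label{thm:generic}
Let $0<\alpha<1$. For all $\omega_0$ in a dense $G_\delta$ subset of $\mathcal X^\alpha$, one of the following holds:
\begin{itemize}
\item[(i)] $T^*<\infty$ and $\int_0^{T^*}\|\omega(t)\|_\infty\,dt=\infty$;
\item[(ii)] $T^*=\infty$ and $\limsup_{t\to\infty}t^{-\gamma}\|\omega(t)\|_\infty=\infty$ for every $\gamma<\gamma_*$.
\end{itemize}
\end{theorem}

\begin{proof}
For $k\in\mathbb N$ and rational $\gamma\in(0,\gamma_*)$, let $F_{k,\gamma}\subset\mathcal X^\alpha$ be the set where \eqref{eq:closed} holds with $N(t)=k(1+t)^\gamma$. It is closed by Remark \ref{rem:basic}. It contains no tied field, by Theorem \ref{thm:tied} with a larger exponent.

Fix $\beta\in(\alpha,1)$. By mollification, the curls of the fields in Theorem \ref{thm:dense} belong to $\mathcal X^\alpha$, and they are dense there. So each $F_{k,\gamma}$ is nowhere dense. The complement of their union is the required set.
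\end{proof}

\begin{example}
Gavrilov's steady flows \cite{Gav} are smooth and compactly supported, and after scaling they belong to $\mathcal X^\alpha$. Like every other element of $\mathcal X^\alpha$, they have arbitrarily small perturbations with unbounded vorticity. Since the complement of $F_{k,\gamma}$ is open, they also have arbitrarily $C^\alpha$-small \emph{smooth} perturbations whose vorticity exceeds any given bound.
\end{example}

The proof of Theorem \ref{thm:dense} uses a plug. A vortex line which enters the plug can leave it as if nothing had happened, but it can also switch to a neighboring line.

\begin{lemma}\label{lem:plug}
Let $O\subset\R^2$ be open, let $\Sigma\subset O$ be compact and connected, and let $\ell,\delta>0$. There is a function $H(z,y)$, with compact support in $[0,\ell]\times O$ and $\|H\|_{C^{1,\beta}(\R^3)}\le\delta$, such that the field $w=(1,\nabla_y^\perp H)$ has the following properties.
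\begin{itemize}
\item[(a)] From every point of $\{0\}\times O$ there starts an integral curve $(z,y(z))$, $0\le z\le\ell$, with $y(z)\in O$ and $y(\ell-z)=y(z)$.
\item[(b)] Any two points of $\{0\}\times\Sigma$ are joined in $[0,\ell]\times O$ by a chain of $w$, whose duration is bounded independently of the points.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the periodic function
\[
\psi(y)=\sin\pi y_1\,\sin\pi y_2\,\big(\sin^2\pi y_1+\sin^2\pi y_2\big)^{(\beta-1)/2}.
\]
Near a point of $\Z^2$ it is homogeneous of degree $1+\beta$ in the coordinates $\sin\pi y_i$, so $\psi\in C^{1,\beta}$. The field $V=\nabla^\perp\psi$ vanishes on $\Z^2$. It is tangent to each edge of the unit grid, with speed $\pi(\sin\pi s)^\beta$ at distance $s$ from an endpoint. So each edge is crossed in the same finite time $\tau$.

Let $g\in C_c^\infty(0,1)$ consist of four successive bumps, each of one sign, with integrals $\tau,-\tau,\tau,-\tau$. During each pair of bumps, a solution of $\dot y=g(z)V(y)$ which starts at a lattice point can stay there, or it can cross any one of the four adjacent edges. Thus, for $0\le z\le1$, it can move to any lattice point whose coordinates differ from the initial ones by at most $1$.

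Let $I_n=[\frac\ell{n+1},\frac\ell n]$ and $g_n(z)=|I_n|^{-1}g\big((z-\frac{\ell}{n+1})/|I_n|\big)$. Let $\chi\in C_c^\infty(O)$ equal $1$ near $\Sigma$. For a large $N\ge2$ put
\[
H(z,y)=\sum_{n\ge N}g_n(z)\,\chi(y)\,4^{-n}\psi(2^ny)\quad(z\le\ell/2),\qquad H(\ell-z,y)=-H(z,y).
\]
The $n$th term has $C^{1,\beta}$ norm at most $Cn^62^{-(1-\beta)n}$. So $\|H\|_{C^{1,\beta}}\le\delta$ if $N$ is large. Since $H$ is odd about $\ell/2$, if $y(z)$ solves $\dot y=\nabla^\perp_yH$ then so does $y(\ell-z)$. No solution leaves $O$. To get (a), take any solution on $[0,\ell/2]$, by Peano's theorem, and reflect it.

For $y\in\Sigma$ let $y^{(n)}=2^{-n}\lfloor2^ny\rfloor$, taken componentwise. On $I_n$, near $\Sigma$, the variable $Y=2^ny$ solves $\dot Y=g_nV(Y)$. So for $n>N$ there is a solution on $I_n$ which goes from $y^{(n)}$ to $y^{(n-1)}$ and stays within $C2^{-n}$ of $y$. Together these form a solution which starts from $y$ at $z=0$ and reaches $y^{(N)}$ at $z=\ell/(N+1)$.

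Now let $\tilde y\in\Sigma$ with $|y-\tilde y|<2^{-N}$. On $I_N$ we move on to $\tilde y^{(N)}$, and we rest there until $z=\ell-\ell/(N+1)$. Then we follow the mirror image of the solution built for $\tilde y$. This is an integral curve from $(0,y)$ to $(\ell,\tilde y)$. Going back by (a), we have joined $(0,y)$ to $(0,\tilde y)$ in time $2\ell$. Since $\Sigma$ is compact and connected, a bounded number of such steps joins any two of its points.
\end{proof}

It remains to lead every vortex line into a plug in bounded time. The difficulty is at the zeros of the field and at the edge of its support, where vortex lines are slow. We speed them up near the zeros, and near the edge we use a self-similar array of plugs.

\begin{proof}[Proof of Theorem \ref{thm:dense}]
We identify potentials with $1$-forms. Choose a smooth compact connected domain $K\subset D$ whose interior contains the support of $\bar m$ and whose boundary components are tori. In the channel, take an interval times $\T^2$. In the pipe, take a topological disc times $\T$. In the other cases $D$ is diffeomorphic to $\R^3$, and we take a large solid torus. We now modify $\bar m$ a finite number of times. Each modification is supported in $K$ and is as small as we like in $C^{1,\beta}$.

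\medskip\noindent\textbf{Step 1: the boundary.} Near each component of $\partial K$ choose coordinates $(\vartheta,\varphi,s)\in\T^2\times[0,s_0]$, with $s=0$ on $\partial K$. We take these collars disjoint from each other and from the support of $\bar m$. After replacing $s$ by the integral of the Jacobian in the normal variable, we may assume that the volume element is $d\vartheta\,d\varphi\,ds$.

Add to $\bar m$ a small multiple of $s^{1+\beta}d\varphi$, cut off between $s_0/2$ and $s_0$. With the right sign, the curl becomes
\[
b_*=\kappa s^\beta\partial_\vartheta,\qquad\kappa>0,
\]
for $s\le s_0/2$. Next choose finitely many $a_j\in C_c^\infty(\operatorname{int}K)$ whose curls span $\R^3$ at each point of $K\setminus\{s<s_0/2\}$, and add $\sum c_ja_j$. By Sard's theorem, for almost every small $(c_j)$ the resulting curl $b$ has finitely many zeros in $\operatorname{int}K$, all nondegenerate and none in $\{s\le s_0/2\}$. We still have $b=b_*$ for $s\le s_1$, with some $s_1\in(0,s_0/2)$.

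\medskip\noindent\textbf{Step 2: the zeros.} Consider one zero, placed at the origin. The matrix $Db(0)$ is invertible and traceless. It has no imaginary eigenvalue, since the third eigenvalue would then vanish. Applying Lyapunov's theorem on its stable and unstable subspaces, we get a quadratic form $q$ with $b\cdot\nabla q\ge2|x|^2$ on a small ball $B_0(2r)$. We take these balls disjoint from each other and from $\{s\le s_1\}$. In the ball, $b=\curl a$ with
\begin{equation}\label{eq:poincare}
a(x)=\int_0^1\lambda\,b(\lambda x)\times x\,d\lambda ,
\end{equation}
and $a=O(|x|^2)$.

Let $\zeta\in C_c^\infty(B_0(2r))$ equal $1$ on $B_0(r)$, and add $\mu\zeta|x|^{-\nu}a$ to the potential. For $0<\nu\le1-\beta$ this term is $O(\mu)$ in $C^{1,\beta}$. In $B_0(r)$ the new field is $(1+\mu|x|^{-\nu})b-\mu\nu|x|^{-\nu-2}x\times a$. If $\nu$ is small, its product with $\nabla q$ is at least $\mu|x|^{2-\nu}$. If $\mu>0$ is then taken small, no new zeros appear. We again call the field $b$.

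Along an orbit in $B_0(r)\setminus\{0\}$ we have $\dot q>0$ and $\dot q\ge c|q|^{1-\nu/2}$. If $q\ge0$ initially, then $q^{\nu/2}$ increases at a rate bounded below. So the orbit avoids $0$ and leaves $B_0(r)$ in bounded time. If $q\le0$, the same holds backwards in time.

Let $U$ be $\operatorname{int}K$ with the zeros removed. On $U$ the field $b$ is smooth and does not vanish. Fix $n_0$ with $2^{1-n_0}\le s_1$. Let $K'\subset U$ be obtained from $K$ by removing $\{s<2^{-n_0}\}$ and the balls of radius $r$ around the zeros. It is compact and connected.

\medskip\noindent\textbf{Step 3: the plugs.} A \emph{section} is a compact disc or annulus $S$ transverse to $b$, together with a compact connected \emph{core} $\Sigma$ in its interior. Choose planar coordinates $y$ on $S$ in which the flux of $b$ is $dy_1dy_2$. For small $\ell$, the flow of $b$ identifies $[0,\ell]\times S$ with a \emph{cylinder} in which $b=\partial_z$ and the volume element is $dz\,dy$. Adding $\pm H\,dz$ to the potential, with $H$ from Lemma \ref{lem:plug}, replaces $b$ by $w$ in the cylinder and changes nothing else. We call this \emph{plugging} the cylinder.

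For the collars, consider $b_*$ on $\T^2\times(0,\infty)$, with the section and core
\[
S_*=\{\vartheta=\tfrac12,\ \tfrac13\le s\le\tfrac54\},\qquad\Sigma_*=\{\vartheta=\tfrac12,\ \tfrac12\le s\le1\}.
\]
For small $\ell$ its cylinder $P_*$ lies in $\{\frac12\le\vartheta\le\frac35\}$. The covering map $\pi_n(\vartheta,\varphi,s)=(2^n\vartheta,2^n\varphi,2^ns)$ sends $b_*$ to $2^{n(1-\beta)}b_*$. The sets $\pi_n^{-1}(P_*)$, $n\ge n_0$, lie in $\{s\le s_1\}$ and are pairwise disjoint. Indeed, consecutive ones have disjoint ranges of $\vartheta$, and the others have disjoint ranges of $s$. We call the components of $\pi_n^{-1}(S_*)$ and of $\pi_n^{-1}(P_*)$ the \emph{collar sections} and \emph{collar cylinders}.

Next we choose finitely many \emph{interior sections}. They are discs whose cores are smaller discs, and they are disjoint from each other and from the collar sections. We require that the orbit of each point of $K'$ meet the interior of one of their cores at a time in $(-2,2)$.

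To find them, take finitely many flow boxes $[-\eta,\eta]\times\Delta\subset U$, with $\eta<1$, and closed discs $\Delta'\subset\operatorname{int}\Delta$, such that the sets $(-\eta,\eta)\times\Delta'$ cover $K'$. We treat the boxes one at a time. The sections chosen so far form a locally finite family in $U$. By transversality they meet each segment $[-\eta,\eta]\times\{y\}$ in finitely many points. So each $y\in\Delta'$ is the center of a closed disc $\Delta_y\subset\Delta$ such that $J_y\times\Delta_y$ misses them, for some open interval $J_y\subset(-\eta,\eta)$. Cover $\Delta'$ by finitely many of the concentric open discs of half the radius. Place the corresponding discs $\Delta_y$ at distinct heights in the intervals $J_y$, with the closed discs of half the radius as cores.

Now fix $\ell\le1$ so small that all the cylinders are disjoint. This is possible because only finitely many collar sections come near the interior ones. Plug each interior cylinder. In each collar, let $A$ be the $1$-form which plugs $P_*$, and add
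\[
\sum_{n\ge n_0}2^{-n(2+\beta)}\pi_n^*A .
\]
The coefficients of the $n$th term are $2^{-n(1+\beta)}A_i\circ\pi_n$. The supports are disjoint, so the sum has $C^{1,\beta}$ norm at most $C\|A\|_{C^{1,\beta}}$. Let $m_0$ be the final potential and $\omega_0=\curl m_0$. On $\pi_n^{-1}(P_*)$, the map $\pi_n$ sends $\omega_0$ to $2^{n(1-\beta)}$ times the plugged field of $P_*$. So chains in $P_*$ lift to chains of $\omega_0$, and their duration is multiplied by $2^{-n(1-\beta)}$.

\medskip\noindent\textbf{Step 4: the chains.} Call a point of $U$ \emph{free} if it does not lie in the part $0<z<\ell$ of any cylinder. Points of sections are free, and $\omega_0=b$ at free points. Every point of $U$ is joined to a free point by an integral curve of $\omega_0$ of duration at most $1$.

If two free points lie on one orbit of $b$, they are also joined by an integral curve of $\omega_0$ of the same duration. Indeed, the orbit crosses finitely many cylinders between them, each from end to end, and we replace each crossing using Lemma \ref{lem:plug}(a). This applies to the collar cylinders too, because the path $y(z)$ retraces itself and so lifts to a closed path.

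We claim that every free point $x$ is joined to an interior core by a chain of bounded duration. If $x\in K'$, this follows from the choice of the sections. If $x$ lies in one of the balls around the zeros, its orbit reaches $K'$ in bounded time by Step 2, and hence reaches a core.

Suppose finally that $2^{-n-1}\le s(x)\le2^{-n}$ with $n\ge n_0$. The orbit of $x$ reaches $\pi_n^{-1}(\Sigma_*)$ in time at most $C2^{-n(1-\beta)}$. By Lemma \ref{lem:plug}(b), each point of $\Sigma_*$ is joined in $P_*$ to a point of $\Sigma_*$ with $s=1$. Lifting this chain, we reach a free point with $s=2^{-n}$ in a further time $C2^{-n(1-\beta)}$. We repeat with $n-1,\dots,n_0$. The durations are summable, and we end at a free point of $K'$. This proves the claim.

For each interior core, consider the points of $K'$ whose orbit meets the interior of that core at a time in $(-2,2)$. These finitely many sets are open in $K'$ and cover it, and the claim used only cores for which the set is non-empty. If two of the sets intersect, the two cores are joined by an orbit in time less than $4$. Since $K'$ is connected, Lemma \ref{lem:plug}(b) shows that all points of these cores are joined to each other in bounded time. So the same is true of all points of $U$. Since $U$ is dense in $K$, \eqref{eq:tied} follows.
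\end{proof}

\section{Growth near a zero of the vorticity}\label{sec:local}

In this section $\Omega$ is $\T^3$ or any smooth bounded domain, and the vorticity need not vanish at the boundary. Let $\mathcal N^\alpha$ be the closure in $C^{1,\alpha}(\overline\Omega)$ of the set of smooth divergence-free velocities, tangent to $\partial\Omega$, whose curl vanishes at some point of $\Omega$.

\begin{theorem}\label{thm:local}
Let $0<\alpha<\frac1{30}$. For all $u_0$ in a dense $G_\delta$ subset of $\mathcal N^\alpha$,
\[
\sup_{0\le t<T^*}\|\omega(t)\|_\infty=\infty .
\]
\end{theorem}

\begin{example}
The Taylor--Green vortex belongs to $\mathcal N^\alpha$. A nondegenerate zero persists under uniformly small perturbations, by degree theory. So $\mathcal N^\alpha$ contains a full neighborhood, in the little H\"older space of velocities, of every smooth field whose curl has a nondegenerate zero.
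\end{example}

We have not tried to optimize the exponent $\frac1{30}$. The proof needs a tied field whose copies tile space.

\begin{lemma}\label{lem:cube}
For each $\beta\in(0,1)$ there is $m_*\in C^{1,\beta}(\R^3)$, supported in $Q=[0,1]^3$, such that $\curl m_*$ is tied on $Q$ and $\int m_*\cdot\curl m_*\neq0$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:dense} to a potential with non-zero helicity. After translating and scaling, we obtain $m_0$ with $\int m_0\cdot\curl m_0\ne0$, whose curl is tied on a smooth domain $K$ with $0\in K\subset B_0(\frac12)$.

Let $h_n=2^{-n-2}$ and $Q_n=[h_n,1-h_n]^3$. A \emph{piece} of level $n$ is a set $x+h_nK$ with $x\in Q_n$. It is contained in $Q_{n+1}$. We select pieces with disjoint interiors, starting from one piece of level $0$. Pieces of level $n=1,2,\dots$ are then added in rounds. In each round we add a maximal family of them, each of which touches a piece selected before that round.

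We claim that after $J$ rounds, with $J$ independent of $n$, every piece of level $n$ meets a selected piece. Let $x\in Q_n$. By induction on $n$, some selected piece of lower level contains a point $\tilde x$ with $|x-\tilde x|\le Ch_n$. Note that $\tilde x\in Q_n$. Suppose that $x+h_nK$ meets no selected piece at the start of a round. Slide it towards $\tilde x+h_nK$ until it first touches one. By maximality, the round adds either the piece in this position or a piece which overlaps it. So it adds a piece inside $B_x(C'h_n)$. By comparing volumes, this can happen only a bounded number of times, and the claim follows. We perform $J$ rounds at each level.

Let $m_*$ be the sum of $h_n^{1+\beta}m_0((\cdot-x)/h_n)$ over all selected pieces. Their interiors are disjoint, so $m_*\in C^{1,\beta}$, and their helicities add and have the same sign. On a piece of level $n$, \eqref{eq:tied} holds with constant $Lh_n^{1-\beta}$. Each piece is connected to the first one through touching pieces, at most $J$ of each level. The union of the pieces is dense in $Q$. So \eqref{eq:tied} holds on $Q$ with constant $2JL\sum_nh_n^{1-\beta}$.
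\end{proof}

The idea is to surround one small tied cube by a buffer of much smaller ones. While the vorticity stays bounded, the buffer cannot be deformed much, so it keeps the rest of the fluid away. It also induces almost no velocity. The central cube therefore moves in a nearly linear external flow, and linear flows drop out of \eqref{eq:transport} when $X$ is a dilation.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix $M\in\mathbb N$, and let $F_M\subset\mathcal N^\alpha$ be the set where \eqref{eq:closed} holds with $N(t)=M$. It is closed, and it suffices to show that its complement is dense.

Let $\bar u$ be smooth, with $\curl\bar u$ vanishing at an interior point, which we take to be $0$. Define $a$ by \eqref{eq:poincare} with $b=\curl\bar u$, and let $\zeta$ be a cutoff equal to $1$ near $0$. Subtracting $\mathbb P(\zeta(x/\eta)a)$ changes $\bar u$ by $O(\eta^{1-\alpha})$ in $C^{1,\alpha}$. So we may assume that $\curl\bar u=0$ near a cube $\mathcal Q=[-r_0,r_0]^3$, where $r_0$ is a small power of $\frac12$.

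Let $\beta=\frac1{30}$ and let $\eps$ be a small power of $\frac12$. Tile $\mathcal Q$ by the \emph{central cube} $K=[0,\eps^{20}]^3$ and by \emph{buffer cubes} of side $\eps^{30}$. Writing the tiles as $x_j+h_jQ$, put
\[
u_0=\bar u+\mathbb P\sum_jh_j^{1+\beta}\,m_*\Big(\frac{x-x_j}{h_j}\Big).
\]
Since $\alpha<\beta$, we have $u_0\to\bar u$ in $C^{1,\alpha}$ as $\eps\to0$. Mollifying the sum shows that $u_0\in\mathcal N^\alpha$. Suppose that $u_0\in F_M$. We shall reach a contradiction for small $\eps$.

Below, constants may depend on $M$, $\bar u$, $r_0$ and $\Omega$, but not on $\eps$ or $t$. On the torus we lift $u$ and $\Phi_t$ to $\R^3$ and fix one copy of $\mathcal Q$.

\medskip\noindent\textbf{Step 1: distortion.} By \eqref{eq:tied} and \eqref{eq:cauchy}, the image under $\Phi_t$ of a tile of side $h$ has diameter at most $Ch^{1-\beta}$. This is at most $C\eps^{19}$ for the central cube and $C\eps^{29}$ for a buffer cube. Adding these bounds along a segment gives
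\begin{equation}\label{eq:lip}
|\Phi_t(x)-\Phi_t(y)|\le C_1\eps^{-1}\big(|x-y|+\eps^{20}\big),\qquad x,y\in\mathcal Q.
\end{equation}
We claim that
\begin{equation}\label{eq:inverse}
\Phi_t(B_x(\lambda))\supset B_{\Phi_t(x)}(c\eps^2\lambda)\qquad\text{for }x\in K,\quad\eps^{16}\le\lambda\le r_0/4 .
\end{equation}
Let $l$ be the distance from $\Phi_t(x)$ to $\Phi_t(\partial B_x(\lambda))$. The preimage of a shortest segment is a curve in $\overline{B_x(\lambda)}$ from the center to the boundary. For $\eps^{20}\le h\le\lambda$, its $h$-neighborhood lies in $\mathcal Q$ and has volume at least $c\lambda h^2$. By \eqref{eq:lip} this neighborhood is mapped into a ball of radius $l+2C_1h/\eps$. Since volume is preserved,
\[
l+2C_1h/\eps\ge c(\lambda h^2)^{1/3}.
\]
Take $h=c_1\eps^3\lambda$, which is admissible for small $\eps$. Then $l\ge(c\,c_1^{2/3}-2C_1c_1)\eps^2\lambda$. For a small fixed $c_1$ this is \eqref{eq:inverse}.

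Let $\xi(t)$ be the trajectory of the particle $(-\eps^{16},0,0)$. By \eqref{eq:lip} and \eqref{eq:inverse},
\begin{equation}\label{eq:geometry}
c\eps^{18}\le|x-\xi|\le C\eps^{15}\ \text{ for }x\in\Phi_t(K),\qquad B_\xi(c\eps^2)\subset\Phi_t(\mathcal Q).
\end{equation}

\medskip\noindent\textbf{Step 2: the velocity.} Let $m^c$ and $\omega^c$ be the potential and the vorticity of the central cube, transported by \eqref{eq:push}. Write
\[
u=u^c+u^b+u^f,
\]
where $u^c=\mathcal B\omega^c$, and $u^b$ is $\mathcal B$ applied to the vorticity carried by the buffer cubes.

Suppose that a field has mean zero, is bounded by $M$, and is supported in a set $A$ of diameter at most $R$. Then its Biot--Savart velocity at $x$ is at most
\[
CM\int_A\min\big(|x-y|^{-2},\,R|x-y|^{-3}\big)\,dy .
\]
This uses the zero mean when $x$ is at distance at least $2R$ from $A$, and only the size of the kernel otherwise. We apply it to the image of each tile. The images of the buffer cubes have disjoint interiors and bounded total volume, and $|\Phi_t(K)|=\eps^{60}$. With \eqref{eq:geometry} we obtain
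\begin{equation}\label{eq:near}
\|u^b\|_\infty\le C\eps^{29}|\log\eps|,\qquad|u^c(\xi)|\le C\eps^{60+19-54}=C\eps^{25}.
\end{equation}
We also have $\|u^c\|_\infty+\|u^c\|_2\le C$, and $\|u\|_\infty\le C$ by \eqref{eq:vel}. So $u^f$ is bounded. It is divergence-free and curl-free in $B_\xi(c\eps^2)$, hence harmonic there, and $|D^2u^f|\le C\eps^{-4}$ on the ball of half the radius. Therefore
\begin{equation}\label{eq:far}
\big|u^f(x)-u^f(\xi)-(x-\xi)\cdot\nabla u^f(x)\big|\le C\eps^{26}\qquad\text{for }|x-\xi|\le C\eps^{15}.
\end{equation}

\medskip\noindent\textbf{Step 3: the virial.} Let $G(t)=\int m^c\cdot(x-\xi(t))\,dx$. By \eqref{eq:moment} and \eqref{eq:geometry}, $G$ is bounded on $[0,\infty)$. Put $v=u^b+u^f$. Since $\dot\xi=u(\xi)$, \eqref{eq:transport} and \eqref{eq:self} give
\[
\frac{dG}{dt}=\frac52\|u^c\|_2^2+\int m^c\cdot\big(v-(x-\xi)\cdot\nabla v-u(\xi)\big).
\]

We bound the first term from below by means of the helicity. The field $u^c-m^c$ is a gradient, so by \eqref{eq:inv},
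\[
\int u^c\cdot\omega^c=\int m^c\cdot\omega^c=\eps^{20(4+2\beta)}\int m_*\cdot\curl m_* .
\]
Since $\|\omega^c\|_2^2\le M^2\eps^{60}$, it follows that $\|u^c\|_2^2\ge c\eps^{100+80\beta}\ge c\eps^{103}$.

For the second term we use the identity $u^b-(x-\xi)\cdot\nabla u^b=\curl\big((x-\xi)\times u^b\big)+3u^b$. The term becomes
\[
\int\omega^c\cdot\big((x-\xi)\times u^b\big)+\int m^c\cdot Z,
\]
where
\[
Z=3u^b-u^b(\xi)-u^c(\xi)+\big(u^f-u^f(\xi)-(x-\xi)\cdot\nabla u^f\big).
\]
By \eqref{eq:geometry} and \eqref{eq:near}, the first integral is $O(\eps^{60+15+29}|\log\eps|)$. Take a ball of radius $C\eps^{19}$ containing $\Phi_t(K)$. There $Z$ is divergence-free, and $|Z|\le C\eps^{25}$ by \eqref{eq:near} and \eqref{eq:far}. Formula \eqref{eq:poincare}, based at the center of this ball, gives $Z=\curl Y$ with $|Y|\le C\eps^{44}$. So $\int m^c\cdot Z=\int\omega^c\cdot Y=O(\eps^{104})$. Altogether,
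\[
\frac{dG}{dt}\ge c\eps^{103}-C\eps^{104}|\log\eps|\qquad\text{for all }t\ge0 .
\]
For small $\eps$ the right side is a positive constant, which contradicts the boundedness of $G$. Hence $u_0\notin F_M$, and Baire's theorem completes the proof.
\end{proof}

\end{document}
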